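\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}
\newtheorem*{corollary}{Corollary}
\newtheorem*{maintheorem}{Theorem}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newtheorem*{notation}{Notation}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\Top}{\mathrm{Top}}
\DeclareMathOperator{\Ham}{Ham}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ev}{ev}

\begin{document}

\title{Delzant's theorem for finite group actions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that if the group of Hamiltonian diffeomorphisms of a closed
$2n$-dimensional symplectic manifold contains $(\Z/r)^n$ for
arbitrarily large $r$, then the manifold is homeomorphic to a
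symplectic toric manifold. It is diffeomorphic to one if $n\le3$ or
if every $r$ occurs. This answers a question of Mundet i Riera in the
topological category.
\end{abstract}

\maketitle

\section{Introduction}\label{section: 1}

A basic problem on transformation groups is to decide how far a
manifold with actions of large finite abelian groups must resemble a
manifold with a torus action. In symplectic geometry, the model is
Delzant's theorem: a closed connected $2n$-dimensional symplectic
manifold with an effective Hamiltonian $T^n$ action is a smooth
projective toric variety \cite{D}. Mundet i Riera asks whether the
manifold still supports a toric structure when $T^n$ is replaced by
the groups $(\Z/r)^n$ for arbitrarily large $r$
\cite[Question 5.3]{Mu}. The actions for different $r$ are unrelated,
so one cannot pass to a limit. Indeed, there are closed manifolds with
effective actions of arbitrarily large cyclic groups and no effective
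circle action, see \cite[Section 3]{Mu}. We prove the following.

\begin{maintheorem}
Let $(M,\omega)$ be a closed connected symplectic manifold of
dimension $2n$. Assume that $\Ham(M,\omega)$ contains $(\Z/r)^n$ for
arbitrarily large $r$. Then there are a symplectic toric manifold
$(X,\omega_X)$ and a homeomorphism $M\to X$ which pulls $[\omega_X]$
back to $[\omega]$. If $n\le3$, or if $\Ham(M,\omega)$ contains
$(\Z/r)^n$ for every $r$, then $X$ can be chosen diffeomorphic to $M$.
\end{maintheorem}

Thus, a closed connected smooth $2n$-manifold is diffeomorphic to a
symplectic toric manifold if and only if, for some symplectic form,
its Hamiltonian group contains all the groups $(\Z/r)^n$. The rank $n$
cannot be lowered when $n\ge3$. The product of the quadric threefold
with $(S^2)^{n-3}$ has an effective Hamiltonian $T^{n-1}$ action, but
its integral cohomology is not generated in degree two. Two stronger
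readings of the question are not settled here. We do not prove that
$M$ is symplectomorphic to $X$, and for $n\ge4$ we obtain a
diffeomorphism only from a sufficiently divisible $r$.

To our knowledge, the best earlier result in general dimension is
\cite[Theorem 5.4]{Mu}. It says that under the hypothesis of the
theorem $H^*(M;\Z)$ is free and vanishes in odd degrees. Its proof
uses the integral Arnold conjecture, and it is our starting point. It
determines neither the fundamental group nor the cohomology ring. For
Fano type varieties, there is a birational analogue by Moraga
\cite{Mo}.

The plan of the proof resembles that of Kim's symplectic version of Frankel's
theorem \cite{K}. Having no moment map, Kim works with a generalized
one and its x-ray, which is controlled by the cones of weights at the
fixed points. He argues by induction on fixed submanifolds of
subgroups, excludes the bad x-rays in dimension four, and concludes
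that an extremal fixed component carries the fundamental group. A
finite group has not even a generalized moment map. We show that the
cones at its fixed points still fit together into the x-ray of a toric
manifold, again by induction from dimension four. Then we show that an
extremal fixed point carries the fundamental group, using holomorphic
spheres in place of gradient lines.

Several ideas are borrowed. The construction of the fan is
modeled on arguments for torus actions by Masuda--Panov \cite{MP} and
Ishida--Karshon \cite{IK}, and the map to the toric manifold is a
smooth version of a construction of Cox \cite{C}. The use of an
evaluation map of degree one is due to Eliashberg, Floer and McDuff
\cite{Mc}. It is applied to fillings of the unit cotangent bundle of a
torus in \cite{BGM}, \cite{GKZ}. The homeomorphism comes from
Sullivan's characteristic variety argument, see \cite{MM}.

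In Section~\ref{section: 2}, we describe the action near its fixed
submanifolds, and construct $X$ and a map $f:M\to X$. In
Section~\ref{section: 3}, we show that $f$ is a homotopy equivalence
on each of these submanifolds, and deduce the theorem.

\section{Local description of the action and its x-ray}
\label{section: 2}

From now on, we assume only that $H^{\rm odd}(M;\Z)=0$ and that
$(\Z/r)^n$ acts effectively and symplectically for one large $r$. This
is allowed by \cite[Theorem 5.4]{Mu}. If $n=1$, then $M$ is a sphere,
so let $n\ge2$. By Poincar\'e duality $H^*(M;\Z)$ is free. Hence, over
any field the sum of the Betti numbers is the Euler characteristic
$\chi$ of $M$, and $\chi\ge n+1$. We use Smith's inequality
\cite{AP}: the sum of the mod $p$ Betti numbers does not increase on
passing to the fixed set of a $p$-group. For toric varieties, see
\cite{Fu}.

\begin{notation}
Let $\kappa$ be a common multiple of the orders of all elements of
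finite order in $GL(\chi,\Z)$. Let $A\cong(\Z/s)^n$ be the subgroup of
$\kappa$-th powers in the acting group, where $s=r/\gcd(r,\kappa)$. We
take $r$ so large that $A$ has a Sylow $p$-subgroup
$P\cong(\Z/q)^n$ with $q>2\chi$. In particular, $q\ge7$.
\end{notation}

\begin{lemma}\label{lemma: vertices}
The set $M^P$ consists of $\chi$ points, and they are fixed by $A$. At
each of them, the weights form a basis of $\Hom(P,S^1)$ over $\Z/q$.
\end{lemma}

\begin{proof}
Let $g_1,\dots,g_n$ generate the Sylow $p$-subgroup of $(\Z/r)^n$, and
let $M_k$ be the common fixed set of $g_1^\kappa,\dots,g_k^\kappa$. By
Smith's inequality, $H^*(M_k;\Q)$ has dimension at most $\chi$, so
$g_{k+1}^\kappa$ acts trivially on it. The Lefschetz formula gives
$\chi(M_{k+1})=\chi(M_k)$. Thus, $\chi(M^P)=\chi$.

At a fixed point, the tangent space is a faithful complex
$n$-dimensional representation of $P$. So, its weights form a basis,
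and the point is isolated. Finally, $(\Z/r)^n$ permutes these $\chi$
points, and its $\kappa$-th powers fix them.
\end{proof}

A \emph{face} is a component of $M^H$ for a subgroup $H$ of $P$. It is
a symplectic submanifold. Faces of dimension $0$, $2$ and $2n-2$ are
called \emph{vertices}, \emph{edges} and \emph{facets}. For a face
$F$, let $P_F$ be the subgroup fixing $F$ pointwise, and let $F^\circ$
be the complement in $F$ of all smaller faces.

\begin{lemma}\label{lemma: faces}
Let $F$ be a face of dimension $2k$.
\begin{enumerate}
\item[i.] $F$ contains a vertex. Each point of $F^\circ$ has the
stabilizer $P_F\cong(\Z/q)^{n-k}$, which acts near that point as it
does on $\C^{n-k}\times\R^{2k}$ by coordinatewise rotations of the
first factor.
\item[ii.] $H^{\rm odd}(F;\F_p)=0$, and $\chi(F)$ is the number of
vertices of $F$. In particular, an edge is a sphere with two vertices.
\item[iii.] Let $E$ be the $p$-torsion subgroup of
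$P/P_F\cong(\Z/q)^k$. The restriction of $H_E^*(F;\F_p)$ to the
vertices is injective. If $k\ge1$, the union of the edges of $F$ is
connected.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $b(F)$ be the sum of the mod $p$ Betti numbers of $F$. By Smith's
inequality, $|F\cap M^P|\le b(F)$, and the sum of $b(F)$ over the
components of $M^H$ is at most $\chi=|M^P|$. Hence,
$b(F)=|F\cap M^P|$ for every face. So $F$ contains a vertex, and by
Lemma~\ref{lemma: vertices} it is a coordinate subspace in a linear
chart there. The normal representation of $P_F$ is constant along $F$.
A point of $F$ with a larger stabilizer lies in a smaller face. This
proves i.

The group $P/P_F$ acts freely on $F^\circ$. So, if $k\ge1$, the Euler
characteristic with compact supports of $F^\circ$ is divisible by $q$.
Summing over the faces in $F$, we get $\chi(F)\equiv b(F)$ mod $q$.
Both numbers have absolute value at most $\chi<q/2$, so they are
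equal. This proves ii.

By i, $F^E$ is the set of vertices of $F$. The set $F_1$ of points
whose stabilizer in $E$ has index at most $p$ is the union of the
edges. Since $b(F^E)=b(F)$, the map
$H_E^*(F;\F_p)\to H_E^*(F^E;\F_p)$ is injective \cite{AP}. By the
Chang--Skjelbred lemma \cite{CS}, it has the same image as
$H_E^*(F_1;\F_p)\to H_E^*(F^E;\F_p)$. In degree zero, this says that
$F_1$ is connected.
\end{proof}

Let $D_1,\dots,D_m$ be the facets. They meet transversely, and $A$
preserves every face because it fixes the vertices. An invariant
tubular neighborhood of $D_i$ gives an $A$-equivariant complex line
bundle $L_i$ with an invariant section $s_i$ which vanishes exactly on
$D_i$, transversely and with the symplectic orientation. We write
$[D_i]=c_1(L_i)$.

\begin{lemma}\label{lemma: span}
The classes $[D_i]$ span $H^2(M;\Q)$, and $b_2(M)\le m-n$. Likewise,
for each face $F$, the faces of codimension two in $F$ span
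$H^2(F;\Q)$.
\end{lemma}

\begin{proof}
We use only Lemma~\ref{lemma: faces}, so the argument applies also to
$F$ with the group $P/P_F$. By ii of that lemma, $H^1(M;\Z)=0$ and
$H^*(M;\Z)$ has no $p$-torsion. Also, each $g\in P$ has the Lefschetz
number $\chi(M^g)=\dim H^*(M;\Q)$, and so acts trivially on
$H^*(M;\Q)$. Multiplying by the order of the torsion subgroup, we see
that $H^2(M;\Z)^P$ maps onto $H^2(M;\F_p)$. Since $H^1(M;\Z)=0$ and
there is a fixed point, the spectral sequence of the Borel
construction gives an exact sequence
\begin{equation}\label{eq: line bundles}
0\to\Hom(P,S^1)\to H^2_P(M;\Z)\to H^2(M;\Z)^P\to0.
\end{equation}
The middle group classifies equivariant line bundles \cite{HY}.

Let $L$ be an equivariant line bundle. Choose integers $a_i$ such that
$P_{D_i}$ acts on $L$ and on $L_i^{a_i}$ by the same character over
$D_i$. For each vertex $x$, the group $P$ is the product of the
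$P_{D_i}$ with $x\in D_i$. Hence, $P$ acts trivially on the fibers of
$L\otimes\bigotimes_iL_i^{-a_i}$ over all vertices. By
Lemma~\ref{lemma: faces}-iii,
$$c_1(L)\equiv\sum a_i[D_i]\pmod p.$$
So, the $[D_i]$ span $H^2(M;\F_p)$, and therefore $H^2(M;\Q)$. Taking
for $L$ the trivial bundle twisted by characters of $P$, we get $n$
independent relations among the $[D_i]$ mod $p$. Thus,
$b_2(M)\le m-n$.
\end{proof}

The weights of $P$ are defined only modulo $q$. We now lift them to a
lattice. Put
$$\Lambda=\Big\{a\in\Z^m \Bigm| \sum a_i[D_i]=0\Big\},\qquad
N=\Hom(\Lambda,\Z),$$
and define $v_i\in N$ by $\langle a,v_i\rangle=a_i$. Let $e$ be an
edge. It lies in $n-1$ facets $D_j$, $j\in I$, and meets a further
facet at each of its vertices, say $D_i$ and $D_{i'}$. Put
$d_j=\langle[D_j],[e]\rangle$. Evaluating a relation on $[e]$ gives
\begin{equation}\label{eq: wall}
v_i+v_{i'}+\sum_{j\in I}d_jv_j=0.
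\end{equation}
The union of the edges is connected. So, a rational relation among the
$[D_i]$ is determined by its $n$ coefficients at any one vertex, and
it is integral if these are. By Lemma~\ref{lemma: span}, $\Lambda$ has
rank at least $n$. It follows that for each vertex $x$, the $v_i$ with
$x\in D_i$ form a basis of $N$. For a face $F$, let
$\sigma_F\subset N_\R$ be the cone generated by the $v_i$ with
$F\subset D_i$.

\begin{lemma}\label{lemma: fan}
The assignment $F\mapsto\sigma_F$ is a bijection from the faces onto
the cones of a complete smooth fan.
\end{lemma}

\begin{proof}
Let $F$ be a face of dimension $2k$. Take an abstract simplicial cone
of dimension $k-k'$ for each face $F'\subset F$ of dimension $2k'$,
and glue these cones according to the inclusions of faces. We get a
cone complex $C(F)$. The $v_i$ define a map
$$\phi_F:C(F)\to N_\R/\operatorname{span}\sigma_F\cong\R^k,$$
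which is linear and injective on each cone. We show by induction on
$k$ that $\phi_F$ is a homeomorphism. The case $F=M$ is the lemma.

The case $k=0$ is trivial, and $k=1$ follows from \eqref{eq: wall}.
Let $k\ge2$. Near an interior point of the cone of a proper face $F'$,
the complex is a neighborhood of the origin in
$\R^{k-k'}\times C(F')$, and $\phi_F$ has the form
$(a,b)\mapsto(a+\ell(b),\phi_{F'}(b))$ with $\ell$ continuous. So,
away from the apex, $\phi_F$ is a proper local homeomorphism, that is,
a finite covering of $\R^k\setminus0$. The covering is connected by
Lemma~\ref{lemma: faces}-iii. If $k\ge3$, we are done.

Let $k=2$, and let $w$ be the number of sheets. The edges of $F$ form
a cycle $e_1,\dots,e_l$, where $l=\chi(F)$. Let $d_j$ be the
self-intersection of $e_j$ in $F$. By \eqref{eq: wall}, the
corresponding vectors in $\Z^2$ satisfy
$\bar v_{j-1}+\bar v_{j+1}+d_j\bar v_j=0$. For a cyclic sequence of
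positive bases of $\Z^2$ with these relations, the winding number
satisfies $12w=\sum d_j+3l$ \cite{HM}.

The classes $c_1(F)$ and $\sum[e_j]$ both take the value $d_j+2$ on
$e_j$. By Lemma~\ref{lemma: span} they agree rationally. Hence,
$$c_1(F)\cdot[\omega]>0,\qquad c_1(F)^2=\sum(d_j+2)=12w-l.$$
A closed symplectic four-manifold with $b^+\ge2$ has
$c_1\cdot[\omega]\le0$ by Taubes \cite{Ta}. So $b^+(F)=1$, and
$$w=\frac{c_1(F)^2+\chi(F)}{12}=\frac{1-b_1(F)+b^+(F)}2=1.\qedhere$$
\end{proof}

Let $X$ be the toric variety of this fan, with the tori
$T=\Hom(\Lambda,S^1)$ and $T_\C=\Hom(\Lambda,\C^*)$. Let $O_F$ be the
$T_\C$ orbit corresponding to $\sigma_F$, and let $X_F$ be its
closure. Write $[\omega]=\sum\lambda_i[D_i]$. By \eqref{eq: wall}, the
class $\sum\lambda_i[X_{D_i}]$ takes the value
$$\lambda_i+\lambda_{i'}+\sum_{j\in I}d_j\lambda_j=\int_e\omega>0$$
on each invariant curve $X_e$. So, it is the class of a $T$-invariant
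K\"ahler form $\omega_X$. The moment polytope of $(X,\omega_X)$ with
its faces is the x-ray we wanted. The composite of the following map
with the moment map of $X$ is analogous to the generalized moment map of
\cite{K}.

\begin{lemma}\label{lemma: map}
There are an identification of $A$ with the $s$-torsion subgroup of
$T$ and a smooth map $f:M\to X$ with the following properties.
\begin{enumerate}
\item[i.] $f$ is equivariant, and $y$ and $f(y)$ have the same
stabilizer in $A$.
\item[ii.] $f$ is transverse to each $O_F$, and $f^{-1}(O_F)=F^\circ$.
It preserves the normal orientation of each facet.
\item[iii.] For some neighborhood $U$ of the union of the curves
$X_e$, the map $f:f^{-1}(U)\to U$ is a diffeomorphism which preserves
the orientation of each face.
\item[iv.] $f^*[\omega_X]=[\omega]$ and $f^*c_1(X)=c_1(M)$ in real
cohomology.
\end{enumerate}
\end{lemma}

\begin{proof}
For $u\in\Lambda$, the bundle $\bigotimes L_i^{\langle u,v_i\rangle}$
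is trivial. By \eqref{eq: line bundles} for the group $A$, it is
equivariantly the product of $M$ with a character of $A$. Choose such
trivializations for a basis of $\Lambda$, and take their tensor
products for the other $u$. The characters define a homomorphism
$A\to T$, and the functions
$$f_u=\prod s_i^{\langle u,v_i\rangle}:M^\circ\to\C^*$$
define an equivariant map $f:M^\circ\to T_\C$.

Let $x$ be a vertex of a face $F$, and let $(u^i)$ be the basis dual
to $(v_i)_{x\in D_i}$. The $f_{u^i}$ are the components of $f$ in the
affine chart of $\sigma_x$. Near $F^\circ$, the function $f_{u^i}$ is
$s_i$ times a nowhere zero section of $L_i^{-1}$. So, $f$ extends
smoothly to $M$ and satisfies ii. In particular, $df_x$ is an
isomorphism. Hence, $A\to T$ is injective, and its image is the
$s$-torsion subgroup. An element of $A$ fixing a point of $O_F$ acts
trivially on $X_F$, so on $T_xF$, and so on $F$. This gives i.

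For an edge $e$, the induced map of open annuli $e^\circ/A\to O_e/A$
is an orientation preserving diffeomorphism near the two ends. It is
homotopic to a diffeomorphism relative to smaller neighborhoods of the
ends. Lifting the homotopy, we get an invariant smooth function
$\psi_e:e\to N\otimes\C$, zero near the vertices, such that
$\exp(\psi_e)f$ is a diffeomorphism $e\to X_e$. Extend all the
$\psi_e$ to one invariant smooth function $\psi$ on $M$, and replace
$f$ by $\exp(\psi)f$. This only changes the trivializations. Now $f$
maps the union of the edges bijectively onto $\bigcup X_e$. By ii,
this union is the whole preimage, and $f$ is a local diffeomorphism
along it. Then iii follows from compactness.

By ii, $f^*[X_{D_i}]=[D_i]$, and so $f^*[\omega_X]=[\omega]$. By
Lemma~\ref{lemma: span}, $c_1(M)=f^*\beta$ for some $\beta$. Both
$\beta$ and $c_1(X)$ take the value $2+\sum_{j\in I}d_j$ on $X_e$.
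These curves span $H_2(X;\R)$, so $\beta=c_1(X)$.
\end{proof}

At a point of an edge, the tangent space is a sum of $n$ planes which
are the real isotypic summands for the stabilizer in $P$. They are
symplectically orthogonal. The pullback of the complex structure of
$X$ preserves each of them and induces its symplectic orientation. So,
this pullback is tamed by $\omega$ near the edges. After shrinking
$U$, we fix a $P$-invariant $\omega$-tame almost complex structure $J$
on $M$ for which $f$ is holomorphic on $f^{-1}(U)$. Every face is
$J$-holomorphic. The next lemma shows that the symmetry keeps
$\log f_u$ close to being holomorphic, even along the facets.

\begin{lemma}\label{lemma: logarithm}
For each $u\in\Lambda$, the form $\theta_u=\bar\partial_Jf_u/f_u$ on
$M^\circ$ extends to a one-form of class $C^1$ on $M$.
\end{lemma}

\begin{proof}
Near a point of $F^\circ$, take as coordinates the functions
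$f_{u^i}$ with $F\subset D_i$, together with $P_F$-invariant real
coordinates. Then $f_u$ is a monomial in the former times a smooth
nowhere zero function. So, it suffices to treat $\bar\partial_Jz/z$
for one such coordinate $z=f_{u^i}$. The group $P_{D_i}$ multiplies
$z$ by the $q$-th roots of unity and fixes all the remaining real
coordinates $y_j$. Write
$$\bar\partial_Jz=\alpha\,dz+\beta\,d\bar z+\sum\gamma_j\,dy_j.$$
Since $J$ is invariant, $\alpha$, $\beta$ and $\gamma_j$ have the
weights $0$, $2$ and $1$ modulo $q$. Along $z=0$, the structure $J$
preserves the $z$-plane, commutes with a rotation of order $q$, and
induces the standard orientation. So it is standard on that plane,
and $\alpha=0$ along $z=0$.

Since $q\ge7$, none of the monomials $1$, $\bar z$, $\bar z^2$ occurs
in the Taylor expansions of $\alpha,\beta,\gamma_j$ in $z,\bar z$.
Hence, each coefficient is $z$ times a smooth function, plus a smooth
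function vanishing to order three along $z=0$. Its quotient by $z$ is
of class $C^1$.
\end{proof}

\begin{remark}\label{remark: restriction}
Lemma~\ref{lemma: map}-ii, iii, iv and Lemma~\ref{lemma: logarithm}
remain true for $f:F\to X_F$ and the characters of $O_F$. For the
first Chern class, note that the normal bundle of $F$ is the sum of
the $L_i$ with $F\subset D_i$. So, in $H^2(F;\R)$ the class $[\omega]$
is a linear combination of the faces of codimension two in $F$, and
$c_1(F)$ is their sum.
\end{remark}

\section{Proof}\label{section: 3}

We begin with the counterpart of the criterion on fundamental groups
in \cite[Lemma 3]{K}.

\begin{lemma}\label{lemma: main}
Each face $F$ is simply connected, and $f:F^\circ\to O_F$ induces an
isomorphism on integral homology.
\end{lemma}

\begin{proof}
This is clear for vertices and edges. We use only the properties in
Remark~\ref{remark: restriction}, so we write the proof for $F=M$.

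Choose a primitive $v\in N$ such that $v$ and $-v$ lie in the
interiors of maximal cones. Let $x_-$ and $x_+$ be the corresponding
vertices. Write
$$v=\sum_{x_-\in D_i}m_i^-v_i,\qquad -v=\sum_{x_+\in D_i}m_i^+v_i,$$
with positive coefficients, and put $m_i^\pm=0$ for the other $i$. Let
$\C^*_v\subset T_\C$ be the image of $z\mapsto z^v$. For a compact set
$K\subset M^\circ$, let $\cJ_K$ be the space of smooth $\omega$-tame
almost complex structures which are equal to $J$ outside $K$. They
need not be invariant.

For $J'\in\cJ_K$, let $\cM(J')$ be the set of $J'$-holomorphic maps
$c:\C P^1\to M$ such that
$$c(0)=x_-,\qquad c(\infty)=x_+,\qquad c(\C^*)\subset M^\circ,$$
and each $f_u\circ c$ has order $\langle u,v\rangle$ at $0$ and
$-\langle u,v\rangle$ at $\infty$. The orders make sense because $f$
is holomorphic near the vertices. We do not divide by
reparametrizations. Such a map has intersection number $m_i^-+m_i^+$
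with $D_i$. So, its symplectic area is the constant
$\mathcal A=\sum\lambda_i(m_i^-+m_i^+)$, and its Chern number is
$\sum(m_i^-+m_i^+)$. It is a simple curve, since a factorization
through a $d$-fold cover would be totally branched at $0$ and would
make $v$ divisible by $d$. Define
$$\ev:\cM(J')\to M^\circ,\qquad \ev(c)=c(1).$$

\smallskip
\emph{Step 1:} There is a compact set $B\subset T_\C$ such that
\begin{equation}\label{eq: tube}
f(c(\C^*))\subset B\cdot\C^*_v\cdot f(c(1))
\quad\text{for all }c\in\cM(J').
\end{equation}
The same $B$ works for all structures in $\cJ_K$ close to $J'$.

Let $\langle u,v\rangle=0$. Then $f_u\circ c$ is smooth and nowhere
zero on $\C P^1$, so it is $e^h$ for a smooth function $h$. By
Lemma~\ref{lemma: logarithm}, the form
$\theta=\bar\partial_{J'}f_u/f_u$ is of class $C^1$ on $M$. Using an
embedding of $M$ in a Euclidean space, write it as a finite sum
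$\sum a_j\,db_j$ with $a_j$ of class $C^1$ and $b_j$ smooth. We have
$\bar\partial h=c^*\theta$, and hence
$$\partial\bar\partial h=\sum d(a_j\circ c)\wedge d(b_j\circ c).$$
Wente's inequality \cite{We}, \cite{To} says that a solution of
$d{*}d\varphi=da\wedge db$ on the two-sphere satisfies
$$\max\varphi-\min\varphi\le C\,\|da\|_{L^2}\|db\|_{L^2}$$
with a universal constant $C$. We apply it to the real and imaginary
parts of each term. Since $J'$ is tame, $\|dc\|_{L^2}^2$ is bounded by
a multiple of $\mathcal A$. So, $|h(z)-h(1)|$ is bounded independently
of $z$ and $c$, and locally uniformly in $J'$. Letting $u$ run through
a basis of the characters of $T_\C/\C^*_v$, we obtain
\eqref{eq: tube}.

\smallskip
\emph{Step 2:} If $J_k\to J'$ smoothly in $\cJ_K$, $c_k\in\cM(J_k)$,
and $c_k(1)$ converges in $M^\circ$, then a subsequence of $c_k$
converges smoothly to an element of $\cM(J')$. In particular, $\ev$ is
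proper.

By Step 1, all $f(c_k(\C^*))$ lie in $B'\cdot\C^*_v$ for one compact
$B'\subset T_\C$. The closure of this set in $X$ is obtained by adding
the two points $f(x_\pm)$. By Gromov compactness
\cite[Chapter 5]{MS}, a subsequence converges to a stable map of area
$\mathcal A$. Its image under $f$ lies in this closure, so it meets
the facets only at $x_\pm$.

Let $c$ be a nonconstant component of the limit. At each point of
$c^{-1}(x_\pm)$, the orders of the functions $f_u\circ c$ define a
vector of $N$ in the interior of $\sigma_{x_\pm}$. If
$\langle u,v\rangle=0$, then $|f_u\circ c|$ is bounded above and away
from zero. So, the vector is a positive integer multiple of $v$ over
$x_-$, and of $-v$ over $x_+$. The sum of all these vectors is zero,
because the winding numbers of a map from a punctured sphere to $\C^*$
add up to zero. Thus, the vectors over $x_-$ add up to $dv$ and those
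over $x_+$ to $-dv$, for some integer $d\ge0$. The area of $c$ is then
$d\mathcal A$. Therefore, there is exactly one nonconstant component,
it has $d=1$, and after a reparametrization it belongs to $\cM(J')$.

A stable map without marked points and with only one nonconstant
component has no other component. So, $c_k\circ\rho_k\to c$ smoothly
for some M\"obius maps $\rho_k$. Then $\rho_k^{-1}(0)\to0$,
$\rho_k^{-1}(\infty)\to\infty$, and a subsequence of $\rho_k^{-1}(1)$
converges in $\C^*$. Along it, $\rho_k$ converges to a dilation, which
proves the claim.

\smallskip
\emph{Step 3:} For some $y_0\in M^\circ$, there is exactly one
$c_0\in\cM(J)$ with $c_0(1)=y_0$.

Consider $-\log|\cdot|:T_\C\to N_\R$. The preimage of a maximal cone
is the set where $0<|z_i|\le1$ for all $i$, in the corresponding
chart. There is an $\varepsilon>0$ such that a point of this set lies
in $U$ whenever $n-1$ of its coordinates satisfy $|z_i|<\varepsilon$.
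Hence, the image of $T_\C\setminus U$ lies within a bounded distance
of the union of the cones of dimension $n-2$. The space $N_\R/\R v$
has dimension $n-1$, so it has points arbitrarily far from the
projections of these cones. Thus, with $B$ from Step 1 for $J'=J$, and
with $1\in B$, there is a $t_0\in T_\C$ such that
$B\cdot\C^*_v\cdot t_0\subset U$.

Put $y_0=f^{-1}(t_0)$ and $c_0(z)=f^{-1}(z^vt_0)$. If $c\in\cM(J)$ and
$c(1)=y_0$, then $f\circ c$ lies in $U$ by \eqref{eq: tube}, and so it
is holomorphic. Each $z^{-\langle u,v\rangle}f_u(c(z))$ is then a
holomorphic function on $\C P^1$, hence a constant. So, $c=c_0$.

\smallskip
\emph{Step 4:} Let $W$ be a connected open set containing $y_0$, with
compact closure $K\subset M^\circ$. For a generic $J'\in\cJ_K$ close
to $J$, the space $\cM_W=\ev^{-1}(W)$ is an oriented $2n$-manifold,
and $y_0$ is a regular value of $\ev$ with exactly one preimage.

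Near $0$, the holomorphic coordinates of $c$ are
$z^{m_i^-}e^{h_i(z)}$, and similarly near $\infty$. We use the Banach
manifold of maps of this form with $c(\C^*)\subset M^\circ$, where $c$
and the $h_i$ are of Sobolev class $W^{1,4}$. Its tangent space at $c$
consists of sections of a bundle $E_c$, which is $c^*TM$ over $\C^*$
and is framed by the fields $z_i\,\partial/\partial z_i$ near $0$ and
$\infty$. Near these two points the equation is $\bar\partial h_i=0$.
So, the linearization is an ordinary real linear Cauchy--Riemann
operator on $E_c$. The degree of $E_c$ is the Chern number of $c$
minus $\sum(m_i^-+m_i^+)$, which is zero. Hence, the index is $2n$.

Each $c\in\cM_W$ is simple, so it has an injective point which maps
into $W$. The transversality and orientation arguments of
\cite[Section 3.2]{MS} therefore apply, with variations of $J'$
supported in $K$. They give the first assertion.

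The bundle $E_{c_0}$ is trivialized by the generators of the $T_\C$
action, and the linearization at $c_0$ is the standard $\bar\partial$
on $\C P^1\times\C^n$. It is onto, and evaluation at $1$ maps its
kernel isomorphically to $T_{y_0}M$. By the implicit function theorem,
for $J'$ close to $J$ there is exactly one curve close to $c_0$ with
$c(1)=y_0$, and $\ev$ is a local diffeomorphism there. By Steps 2 and
3, there is no other curve with $c(1)=y_0$.

\smallskip
Now we finish the proof. By Steps 2 and 4, $\ev:\cM_W\to W$ is a
proper map of degree $\pm1$. By Poincar\'e duality, it is onto on
integral homology. Any class in $H_*(M^\circ;\Z)$ is supported in some
$W$, and so is the image of a compact cycle in $\cM_W$. The homotopy
$c\mapsto c(\tau)$, $\delta\le\tau\le1$, stays in $M^\circ$. For small
$\delta$, it moves this image into the part $\Omega$ of $M^\circ$
lying in a fixed small polydisc about $x_-$. So,
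$H_*(\Omega;\Z)\to H_*(M^\circ;\Z)$ is onto. Since $f:\Omega\to T_\C$
is a homotopy equivalence, $f:M^\circ\to T_\C$ is an isomorphism on
homology.

The facets have codimension two, so we can choose $W$ such that
$\pi_1(W)\to\pi_1(M)$ is onto. Then the preimage $\widetilde W$ of $W$
in the universal cover of $M$ is connected. The homotopy
$c\mapsto c(\tau)$, $0\le\tau\le1$, deforms $\ev$ in $M$ to the
constant $x_-$. Hence, $\ev$ lifts to a proper map
$\cM_W\to\widetilde W$. One point of $\widetilde W$ over $y_0$ is a
regular value with a single preimage, so the lift has nonzero degree
and is onto. But no other point over $y_0$ is in its image. Thus, the
universal cover has one sheet.
\end{proof}

Each $f:F^\circ\to O_F$ is proper of degree one. By
Lemma~\ref{lemma: main} and Poincar\'e duality, it is an isomorphism
on cohomology with compact supports. We filter by the dimension of
faces and apply the five lemma and Whitehead's theorem. This shows
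that
\begin{equation}\label{eq: equivalence}
f:F\to X_F\ \text{ is a homotopy equivalence for every face }F.
\end{equation}
The rest of the proof of the theorem is divided by dimension.

\medskip
\emph{Case 1:} $n=2$.

By Freedman \cite{Fr}, an isometry between the intersection forms of
two closed simply connected smooth four-manifolds is induced by a
homeomorphism. We apply this to $f^*$. Also, $M$ is simply connected
and $c_1(M)\cdot[\omega]>0$. Such a symplectic four-manifold is
diffeomorphic to $S^2\times S^2$ or to a blowup of $\C P^2$ \cite{L},
\cite{OO}. The same holds for $X$, and the intersection form
distinguishes these manifolds. So, $M$ is diffeomorphic to $X$.

\medskip
\emph{Case 2:} $n\ge3$.

We use the following facts from simply connected surgery \cite{KS},
\cite{MM}.
\begin{enumerate}
\item[(a)] The homotopy equivalence $f$ has a normal invariant
$\eta\in[X,G/O]$, with image $\eta'\in[X,G/\Top]$. In even dimensions
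at least six, $f$ is homotopic to a diffeomorphism if $\eta=0$, and to
a homeomorphism if $\eta'=0$.
\item[(b)] For a closed connected oriented $2k$-manifold $Y$ with
$k\ge1$, there is a surgery obstruction
$[Y,G/\Top]\to L_{2k}(\Z)$. (For $k\le2$, first multiply by $\C P^2$.)
Its composite with the map $\pi_{2k}(G/\Top)\to[Y,G/\Top]$ induced by
a degree one map $Y\to S^{2k}$ is an isomorphism.
\item[(c)] If $f$ is transverse to a submanifold $Y$, then $\eta'|_Y$
is represented by the normal map $f^{-1}(Y)\to Y$.
\item[(d)] $\Top/O\to G/O\to G/\Top$ is a fibration of infinite loop
spaces with finitely generated homotopy groups. The groups
$\pi_j(\Top/O)$ are finite, and they vanish for $j\le6$, $j\ne3$.
\end{enumerate}

Order the vertices of the moment polytope by a generic linear
function. Let $Z_j\subset X$ be the union of those $O_F$ for which the
highest vertex of $F$ is among the first $j$ vertices. Then $Z_1$ is a
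point, and $Z_j\setminus Z_{j-1}$ is an affine chart $\C^k$ of some
$X_F$. Suppose that $\eta'$ is null-homotopic on $Z_{j-1}$. Then its
restriction to $Z_j$ factors through a map $a$ from
$Z_j/Z_{j-1}=S^{2k}$ to $G/\Top$, and $X_F\to S^{2k}$ has degree one.
By (c) and \eqref{eq: equivalence}, the surgery obstruction of
$\eta'|_{X_F}$ is zero. By (b), $a$ is null-homotopic. Induction on
$j$ gives $\eta'=0$. So, $f$ is homotopic to a homeomorphism, which
pulls $[\omega_X]$ back to $[\omega]$ by Lemma~\ref{lemma: map}-iv.

By (d), $\eta$ comes from the finite group $[X,\Top/O]$, so it has
finite order. If $n=3$, this group is zero because the cohomology of
$X$ is concentrated in even degrees. Then $\eta=0$, and $M$ is
diffeomorphic to $X$.

It remains to treat the case where every $r$ occurs. Let $t$ be the
order of the torsion subgroup of $[M,G/O]\cong[X,G/O]$. It depends
only on $M$. We take a large $r$ divisible by $\kappa t^n$, so that
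$t^n$ divides $s$, and we show that $\eta=0$.

First, we claim that $\eta$ is pulled back from $X/A$. Embed $M$
equivariantly in a real representation of $A$, and compose with
generators of the ring of invariant polynomials. We get an invariant
map $g:M\to\R^l$ which separates orbits and is an immersion on each
$F^\circ$. By Lemma~\ref{lemma: map}-i and ii, $f$ is injective on
each orbit, and the kernel of $df$ along $F^\circ$ is tangent to $F$.
So, $(f,g):M\to X\times\R^l$ is an equivariant embedding. The
stabilizer of $y\in M$ has isomorphic representations on $T_yM$ and
$T_{f(y)}X$, so it acts trivially on the fiber of the normal bundle
$\nu$. Hence, $\nu$ descends to $M/A$.

The same quotient of $A$ acts freely on $F^\circ$ and on $O_F$. By
Lemma~\ref{lemma: main} and the spectral sequence of a covering,
$F^\circ/A\to O_F/A$ is an isomorphism on homology. As in the proof of
\eqref{eq: equivalence}, so is $M/A\to X/A$, and therefore it induces
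an isomorphism on real $K$-theory. After increasing $l$, we obtain an
equivariant isomorphism $\nu\cong f^*\xi$, where $\xi$ is a vector
bundle on $X$ pulled back from $X/A$.

A point $(x,b)\in X\times\R^l$ in a small invariant tubular
neighborhood of $M$ corresponds to a vector in $\nu_y=\xi_{f(y)}$ with
$f(y)$ close to $x$. Transport this vector to $\xi_x$ along the short
geodesic, using an invariant metric and connection, and send the
complement of the neighborhood to infinity. This Pontryagin--Thom
construction gives an equivariant fiberwise map of degree one from
$X\times S^l$ to the fiberwise one-point compactification of $\xi$.
The bundle $\xi$ with this fiber homotopy trivialization represents
$\eta$. Stabilizers act trivially on the fibers of both sphere
bundles, so the whole structure descends to $X/A$. This proves the
claim.

For a positive integer $d$, let $\Phi_d:X\to X$ be the extension of
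the $d$-th power map of $T_\C$. Since $A$ is the $s$-torsion subgroup
of $T$, the map $\Phi_s$ identifies $X/A$ with $X$. Thus,
$\eta=\Phi_s^*\bar\eta$ for some $\bar\eta\in[X,G/O]$. The ring
$H^*(X;\Z)$ is generated by the invariant divisors, so $\Phi_d^*$ acts
on $H^{2k}(X;\Z)$ as multiplication by $d^k$. By (d) and the
Atiyah--Hirzebruch spectral sequence, $[X,G/O]$ has a natural
filtration whose successive quotients are subquotients of
$$H^{2k}(X;\Z)\otimes\pi_{2k}(G/O),\qquad k=1,\dots,n.$$
Hence, $\Phi_s^*$ is a rational isomorphism, and $\bar\eta$ has finite
order. For the induced filtration of the torsion subgroup, $\Phi_t^*$
is zero on each successive quotient. So, $(\Phi_t^*)^n$ kills the
torsion subgroup. Since $t^n$ divides $s$, we get
$\eta=\Phi_s^*\bar\eta=0$. By (a), $f$ is homotopic to a
diffeomorphism, and the theorem is proved.

\medskip
The Hamiltonian hypothesis was used only to know that the odd
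cohomology vanishes, and a single action was used after that. So, the
same proof gives the following.

\begin{corollary}
Let $M$ be a closed connected smooth $2n$-manifold with
$H^{\rm odd}(M;\Z)=0$. There is a positive integer $r_0$, depending
only on the homotopy type of $M$, with the following property. If
$(\Z/r)^n$ acts effectively on $M$, preserving some symplectic form,
and $r\ge r_0$, then $M$ is homeomorphic to a symplectic toric
manifold. If moreover $r_0$ divides $r$, then $M$ is diffeomorphic to
one.
\end{corollary}

\begin{proof}
Only finitely many integers have all their prime power divisors at
most $2\chi$. Take for $r_0$ a multiple of $\kappa t^n$ such that
$r_0/\kappa$ exceeds all of them.
\end{proof}

\end{document}
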